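\documentclass[oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Powers of Markov operators and $L\log\log L$]{On pointwise convergence for powers of Markov operators and the space $L\log\log L$}
\author{Claude}
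\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much integrability is needed for the even powers of a self-adjoint Markov operator to converge almost everywhere. By theorems of Rota (1962) and Ornstein (1968), $L\log L$ suffices and $L^1$ does not. We show that the largest Orlicz space with this property is $L\log\log L$. The same holds for iterated products of conditional expectations and for spherical averages of free group actions, where it closes the gap between results of Bufetov and Tao. The positive part is valid for every sub-Markov operator which is analytic on $L^2$. It rests on a square function estimate for a control system with bounded inputs.
\end{abstract}

\maketitle

\section{Introduction}
Reversible Markov chains, alternating conditional expectations and averages over group actions all lead to a recursion
\begin{equation}\label{eq:orbit}
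x_{n}=Tx_{n-1},\qquad x_0=f,
\end{equation}
where $T$ is a positive operator which contracts both $L^1$ and $L^\infty$. The Ces\`aro means of $(x_n)$ converge almost everywhere for every $f\in L^1$. For the sequence itself to converge one needs more of $T$, and also more of $f$. This article is about the `minimal' condition on $f$.

The classical case is that of a self-adjoint Markov operator on a probability space. Burkholder and Chow \cite{BuCh61} proved that $T^{2n}f$ converges almost everywhere for $f\in L^2$. Stein \cite{St61} extended this to $L^p$, $p>1$, and Rota's martingale argument \cite{Ro62} covers $L\log L$. In 1968, Ornstein \cite{Or68} found a counterexample in $L^1$.

The history repeated itself for the free group $\F$ on $\rho\ge2$ generators. Given a measure preserving action of $\F$ on a probability space, let $\sigma_nf(\omega)$ be the mean of $f(g\omega)$ over all $g\in\F$ of word length $n$. Nevo and Stein \cite{NeSt94} showed that $\sigma_{2n}f$ converges almost everywhere for $f\in L^p$, $p>1$. Bufetov \cite{Bu02} reached $L\log L$ by means of Rota's theorem, and Tao \cite{Ta15} adapted Ornstein's construction to rule out $L^1$. For products of three or more conditional expectations Rota's argument is not available. Here convergence, conjectured by Burkholder, was proved by Delyon and Delyon \cite{DeDe99} in $L^2$ and by Cohen \cite{Co07} in $L^p$, $p>1$, see also \cite{CCL14}.

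In each case the question remains where convergence actually ceases. Rota's proof needs an integrable majorant for a martingale, and for that purpose $L\log L$ cannot be weakened \cite{BlDu63}. We are not aware of an earlier general convergence theorem beyond $L\log L$ in any of the three settings. The following result answers the question for all of them.

\begin{theorem}\label{thm:main}
Let $\Phi$ be a Young function and $\rho\geq 2$. The following assertions, in which all measure spaces are probability spaces, are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\liminf_{t\to\infty}\frac{\Phi(t)}{t\log\log t}>0$.
\item $T^{2n}f$ converges a.e.\ for all self-adjoint Markov operators $T$ and all $f\in L_\Phi$.
\item $(\E_1\cdots\E_k)^nf$ converges a.e.\ for all $k\in\N$, all conditional expectations $\E_1,\dots,\E_k$ and all $f\in L_\Phi$.
\item $\sigma_{2n}f$ converges a.e.\ for all measure preserving actions of $\F$ and all $f\in L_\Phi$.
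\end{enumerate}
\end{theorem}

The feature shared by the three settings is Ritt's condition
\begin{equation}\label{eq:ritt}
\|T^n(I-T)\|_{\mathcal L(L^2)}\le \frac{K}{n+1},\qquad n\in\N_0,
\end{equation}
which says that \eqref{eq:orbit} is a parabolic equation in discrete time. The $L^p$-theory of such operators, $1<p<\infty$, is due to Le Merdy and Xu \cite{LMXu12}. At the endpoint we prove the following, where
\[
\Psi(t)=t\log\log(e^e+t).
\]

\begin{theorem}\label{thm:max}
Let $T$ be a sub-Markov operator on a $\sigma$-finite measure space $(\Omega,\mu)$ which satisfies \eqref{eq:ritt}. If $\Psi(|f|)$ is integrable, then $T^nf$ converges almost everywhere and
\begin{equation}\label{eq:max}
\mu\Big(\sup_{n\ge0}|T^nf|>\lambda\Big)\le C\int_\Omega\Psi\Big(\frac{|f|}{\lambda}\Big)\,d\mu,\qquad\lambda>0,
\end{equation}
where $C$ depends only on $K$.
\end{theorem}

Our pairing of square functions with Orlicz spaces is suggested by systems theory. In \cite{JSZ19}, Jacob, Schwenninger and Zwart studied how an analytic contraction semigroup on a Hilbert space responds to bounded inputs. They split the generator into two square roots, control each factor by a square function estimate, and then pass from bounded inputs to an Orlicz space. Although \eqref{eq:orbit} has no input, for $f\geq0$ the \emph{truncated} orbit $v_n=\min(x_n,1)$ solves a control system with bounded inputs,
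\begin{equation}\label{eq:system}
v_n=Tv_{n-1}+u_n,\qquad 0\le u_n\le1,\qquad \|v_0\|_1+\sum_{n\geq 1}\|u_n\|_1\le\|f\|_1.
\end{equation}
We carry out three loosely analogous steps for \eqref{eq:system}, without quoting results of \cite{JSZ19}. A factorization into square roots gives a square function estimate which involves only $\|f\|_1$. This yields an estimate for a single bounded input, by which $N$ inputs cost a factor $\log N$. Finally, the orbit of a function of height $h$ has to be sampled only about $(\log h)^2$ times in each dyadic interval. This accounts for the iterated logarithm.

Some further debts should be named. The comparison of powers with Ces\`aro means through square functions and high order differences goes back to Stein \cite{St61}. The decomposition \eqref{eq:system} is a relative of the filling scheme \cite{Kr85}, and trading a large function for bounded ones at a logarithmic price is reminiscent of Antonov's work on Fourier series \cite{An96}.

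Section \ref{sec:upper} contains the proof of Theorem \ref{thm:max}. In Section \ref{sec:lower} we show that $\Psi$ is optimal. Theorem \ref{thm:main} is derived in Section \ref{sec:appl}, and Section \ref{sec:outlook} lists some remaining questions.

\subsection{Notions}
Relations between functions are understood almost everywhere. We write $\|\cdot\|_p$ for the norm of $L^p=L^p(\Omega,\mu)$, while $\|\cdot\|$ is the norm or the operator norm of a Hilbert space. Further, $s\wedge t=\min(s,t)$ and $t_+=\max(t,0)$. The set of nonnegative functions in $L^1\cap L^\infty$ is denoted by $\calP$, and $\D=\{1,2,4,8,\dots\}$. By a \emph{Young function} we mean a convex, nondecreasing, unbounded $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. The Orlicz space $L_\Phi$ consists of all $f$ such that $\Phi(c|f|)$ is integrable for some $c>0$.

\begin{definition}
A positive linear operator $T$ on $L^1+L^\infty$ is called sub-Markov if it contracts $L^1$ and $L^\infty$, and hence $L^2$. It is called Markov if moreover $\mu(\Omega)=1$ and $T\one=\one$. It is called analytic if \eqref{eq:ritt} holds for some $K\ge1$.
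\end{definition}

For a sub-Markov operator we put
\[
Mf=\sup_{n\ge0}|T^nf|,\qquad A_Nf=\frac1N\sum_{n=0}^{N-1}T^nf,\qquad Hf=\sup_{N\geq1}A_N|f|.
\]
We use Hopf's maximal inequality, see \cite[Sec.~1.6]{Kr85}:
\begin{equation}\label{eq:hopf}
\mu(Hf>\lambda)\le\lambda^{-1}\|f\|_1,\qquad f\in L^1,\ \lambda>0.
\end{equation}
All our examples are analytic for the following reason, which for projections is due to Delyon and Delyon \cite{DeDe99}.

\begin{proposition}\label{prop:product}
Let $W_1,\dots,W_k$ be self-adjoint operators on $L^2$ with spectrum in $[-\frac12,1]$. Then $T=W_k\cdots W_1$ satisfies \eqref{eq:ritt} with $K=10k$.
\end{proposition}
\begin{proof}
We work with complex scalars. Let $\|g_0\|=1$, $g_i=W_ig_{i-1}$ and $\delta_i=(\|g_{i-1}\|^2-\|g_i\|^2)^{1/2}$. On $[-\frac12,1]$ we have $1-w\le2(1-w^2)$ and $(1-w)^2\le3(1-w^2)$. Therefore $0\le\langle g_{i-1}-g_i,g_{i-1}\rangle\le2\delta_i^2$ and $\|g_{i-1}-g_i\|^2\le3\delta_i^2$. For $\zeta=\langle Tg_0,g_0\rangle$ this gives
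\[
|1-\zeta|\le\sum_i|\langle g_{i-1}-g_i,g_0\rangle|\le2\sum_i\delta_i^2+3\sum_{j<i}\delta_i\delta_j\le2k(1-\|Tg_0\|^2)\le4k(1-|\zeta|).
\]
Thus $|\zeta^n(1-\zeta)|\le4k/(n+1)$ on the numerical range of $T$. By \cite{CrPa17}, the norm of a polynomial in $T$ is at most $1+\sqrt2$ times the supremum of its modulus on the numerical range.
\end{proof}

\section{Orlicz space estimates for analytic sub-Markov operators}\label{sec:upper}
In this section and in the Appendix, $T$ is an analytic sub-Markov operator and $C$ denotes constants which depend only on $K$. For $g\in L^2$ and $a\in\N$ let
\[
\osc_a(g)=\max_{0\le k\le a}\|g-T^kg\|.
\]
We begin with the factorization. The part of the square root of the generator is taken by the square roots of the energy losses, because these are well behaved under truncation.

\begin{lemma}\label{lem:factor}
For $g\in L^2$ and $a\in\N$,
\[
\osc_a(g)^2\le C\sum_{j\ge0}2^{-j/2}\big(\|g\|^2-\|T^{2^ja}g\|^2\big).
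\]
\end{lemma}
\begin{proof}
Let $S_0=I$ and $S_j=T^{2^{j-1}a}$ for $j\ge1$. The operators $S_j^*S_j$ decrease, so we may define
\[
D_j=(S_j^*S_j-S_{j+1}^*S_{j+1})^{1/2}.
\]
Let $U=T^k$ with $k\le a$. Since $U$ is a contraction,
\[
\|(I-U)y\|^2\le2\Re\langle y,(I-U^*)y\rangle\le2\|y\|\,\|(I-U^*)y\|,\qquad y\in L^2.
\]
Together with \eqref{eq:ritt} this shows that
\[
\|(I-U)S_j^*\|^2\le2\|S_j(I-U)\|\le4K2^{-j},\qquad j\ge0.
\]
In particular $(I-U)S_j^*S_j\to0$. As $D_j^2\le S_j^*S_j$, we also get $\|(I-U)D_j\|^2\le4K2^{-j}$. Hence
\[
\|(I-U)g\|=\Big\|\sum_{j\ge0}(I-U)D_j\,D_jg\Big\|\le2\sqrt K\sum_{j\ge0}2^{-j/2}\|D_jg\|.
\]
Now use $\|D_jg\|^2\le\|g\|^2-\|T^{2^ja}g\|^2$ and the Cauchy--Schwarz inequality.
\end{proof}

Let $f\in\calP$ and $x_n=T^nf$. Given a level $\lambda>0$, we define the truncated orbit, the excess, and the input between times $s\le t$ by
\begin{equation}\label{eq:trunc}
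\begin{gathered}
v_n=x_n\wedge\lambda,\qquad z_n=(x_n-\lambda)_+,\\
u_{s,t}=v_t-T^{t-s}v_s=T^{t-s}z_s-z_t.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:square}
With the notation \eqref{eq:trunc}, the following holds.
\begin{enumerate}[label=(\roman*)]
\item $0\le u_{s,t}\le\lambda$ and $\|u_{s,t}\|_1\le\|z_s\|_1-\|z_t\|_1$. In particular, $\|z_n\|_1$ is nonincreasing.
\item $\sum_{a\in\D}\osc_a(v_a)^2\le C\lambda\|f\|_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The function $T^{t-s}v_s$ is nonnegative and bounded by both $x_t$ and $\lambda$. This gives the first claim in (i). The second follows by integrating the second expression for $u_{s,t}$.

For (ii) let $V_n=\|v_n\|^2+2\lambda\|z_n\|_1$. Since
\[
\|v_t\|^2-\|T^{t-s}v_s\|^2=\int u_{s,t}\,(v_t+T^{t-s}v_s)\,d\mu\le2\lambda(\|z_s\|_1-\|z_t\|_1),
\]
we have $0\le\|v_s\|^2-\|T^{t-s}v_s\|^2\le V_s-V_t$. Thus $V_n$ is nonincreasing, and Lemma~\ref{lem:factor} yields
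\[
\sum_{a\in\D}\osc_a(v_a)^2\le C\sum_{j\ge0}2^{-j/2}\sum_{a\in\D}(V_a-V_{2^{j+1}a})\le C\sum_{j\ge0}2^{-j/2}(j+1)V_0.
\]
Finally, $V_0\le2\lambda\|f\|_1$.
\end{proof}

To convert this into pointwise information we use Lemma \ref{lem:app} from the Appendix. For $g\in\calP$ and $a,r\in\N$, it provides a function $\calE_{a,r}(g)\ge0$ with
\begin{equation}\label{eq:err}
\|\calE_{a,r}(g)\|\le C4^{-r}\osc_a(g)
\end{equation}
such that, for $3a\le n<7a$,
\begin{align}
T^ng&\le Cr\,A_{8a}g+\calE_{a,r}(g),\label{eq:size}\\
a\,|T^{n+1}g-T^ng|&\le Cr^2A_{8a}g+\calE_{a,r}(g).\label{eq:slope}
\end{align}
We will apply this to the state at time $a\in\D$ in order to reach the times in $[4a,8a)$. These intervals cover all $n\geq4$. Note also that, for $g\in\calP$,
\begin{equation}\label{eq:trivial}
T^ng\le4Hg\quad(n\le3),\qquad A_{8a}T^ag\le2Hg.
\end{equation}

The next result bounds the response to one bounded input. For self-adjoint Markov operators it also follows from Rota's theorem and Doob's inequality.

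\begin{proposition}\label{prop:bounded}
Let $g\in\calP$ with $g\le1$, and let $0<\varepsilon\le\frac12$. Then
\[
\int(Mg-\varepsilon)_+\,d\mu\le C\|g\|_1\log\frac1\varepsilon.
\]
\end{proposition}
\begin{proof}
For integers $l\le0$, let $v^l_n$, $z^l_n$ and $u^l_{s,t}$ be given by \eqref{eq:trunc} for the orbit $x_n=T^ng$ and the level $2^l$. Then $z_n^0=0$. For $l\le-1$ put
\[
w_n^l=v_n^{l+1}-v_n^l=z_n^l-z_n^{l+1}\in\calP,\qquad B_l=\sum_{a\in\D}\frac1{8a}\sum_{j=0}^{8a-1}u^l_{a,a+j}.
\]
By Proposition \ref{prop:square},
\begin{equation}\label{eq:slices}
\sum_{a\in\D}\osc_a(w_a^l)^2\le C2^l\|g\|_1,\qquad\|B_l\|_1\le\sum_{a\in\D}\big(\|z_a^l\|_1-\|z^l_{16a}\|_1\big)\le4\|g\|_1.
\end{equation}
Choose the integer $h_0\le0$ with $2^{h_0-1}\le\varepsilon<2^{h_0}$ and let $B=\sum_{l=h_0}^{-1}B_l$. We estimate the measure of
\[
\Omega_h=\{2^{h-1}<Mg\le2^h\},\qquad h_0\le h\le0.
\]

Let $a\in\D$ and $4a\le n<8a$. We write $x_a=v_a^{h-2}+\sum_{l=h-2}^{-1}w_a^l$ and apply \eqref{eq:size} to $T^{n-a}w_a^l$ with $r=l-h+3$. Since
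\[
\sum_{l=h-2}^{-1}(l-h+3)w_a^l=\sum_{l=h-2}^{-1}z_a^l,
\]
we obtain
\begin{equation}\label{eq:levels}
x_n\le2^{h-2}+C\sum_{l=h-2}^{-1}A_{8a}z_a^l+G_h,\qquad G_h=\sum_{l=h-2}^{-1}\sup_{b\in\D}\calE_{b,l-h+3}(w_b^l).
\end{equation}
Bounding the supremum by the $\ell^2$-norm, \eqref{eq:err} and \eqref{eq:slices} give
\[
\|G_h\|\le C\sum_{l\ge h-2}4^{h-l}\big(2^l\|g\|_1\big)^{1/2}\le C\big(2^h\|g\|_1\big)^{1/2}.
\]
For $l=h-2$ and $l=h-1$ we have $A_{8a}z_a^l\le2Hg$ by \eqref{eq:trivial}. For $l\ge h$, all $z_t^l$ vanish on $\Omega_h$. Hence $T^jz_a^l=u^l_{a,a+j}$ on $\Omega_h$, and so $A_{8a}z_a^l\le B_l$ there. Taking the supremum over $n$ in \eqref{eq:levels}, with \eqref{eq:trivial} for $n\leq3$, we arrive at
\[
2^{h-2}\le CHg+G_h+CB\qquad\text{on }\Omega_h.
\]
By \eqref{eq:hopf} and Chebyshev's inequality,
\[
2^h\mu(\Omega_h)\le C\|g\|_1+C\int_{\Omega_h}B\,d\mu.
\]
The sets $\Omega_h$ are disjoint and cover $\{Mg>\varepsilon\}$. Summing over $h$ and using \eqref{eq:slices}, we find $\int_{\{Mg>\varepsilon\}}Mg\,d\mu\le C(1+|h_0|)\|g\|_1$.
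\end{proof}

On a finite time horizon this already gives a bound for all of $L^1$.

\begin{corollary}\label{cor:horizon}
For $f\in L^1$, $N\in\N$ and $\lambda>0$,
\[
\mu\Big(\max_{0\le n<N}|T^nf|>\lambda\Big)\le C\log(2N)\,\frac{\|f\|_1}{\lambda}.
\]
\end{corollary}
\begin{proof}
By positivity, homogeneity and monotone convergence we may assume that $f\in\calP$ and $\lambda=1$. Let $u_0=v_0$ and $u_s=u_{s-1,s}$. Then \eqref{eq:system} holds by Proposition~\ref{prop:square}, and for $n<N$,
\[
v_n=\sum_{s\le n}T^{n-s}u_s\le\frac12+\sum_{s<N}\Big(Mu_s-\frac1{2N}\Big)_+.
\]
The last sum is at least $\frac12$ on the set in question. By Proposition \ref{prop:bounded}, its integral is at most $C\log(2N)\|f\|_1$.
\end{proof}

For the infinite horizon, we group the inputs according to the height of $f$.

\begin{proof}[Proof of Theorem \ref{thm:max}]
As before, it suffices to prove \eqref{eq:max} for $f\in\calP$ and $\lambda=1$. Let $r_k=2^{2^k}$ and $h_k=2^{r_k}$ for $k\ge1$, and let $h_0=0$. Then $f$ is the sum of the functions $f_k=f\one_{\{h_{k-1}<f\le h_k\}}$, finitely many of which are nonzero, and
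\begin{equation}\label{eq:m}
m:=\sum_{k\ge1}2^k\|f_k\|_1\le C\int\Psi(f)\,d\mu.
\end{equation}

Fix $k$, write $r=r_k$, and use the notation \eqref{eq:trunc} for the orbit $x_n=T^nf_k$ and the level $1$. For $a\in\D$ let $t_0=a$, and let $t_1<\dots<t_p$ be the points $4a+j\lceil a/r^2\rceil$, $j\geq0$, which lie in $[4a,8a)$. These points depend on $a$, and $p\le4r^2$. Let $4a\le n<8a$ and choose $i\ge1$ with $0\le n-t_i<a/r^2$. By \eqref{eq:slope} for $g=x_a$,
\begin{equation}\label{eq:sample}
v_n\le v_{t_i}+|x_n-x_{t_i}|\le v_{t_i}+CA_{8a}x_a+\calE_{a,r}(x_a).
\end{equation}
The variation of constants formula reads
\[
v_{t_i}=T^{t_i-a}v_a+\sum_{j=1}^iT^{t_i-t_j}u_{t_{j-1},t_j}.
\]
We apply \eqref{eq:size} with parameter $1$ to the first term. With $\varepsilon=2^{-k-4}r^{-2}$, so that $p\varepsilon\le2^{-k-2}$, we get
\begin{equation}\label{eq:voc}
v_{t_i}\le CA_{8a}x_a+\calE_{a,1}(v_a)+2^{-k-2}+\sum_{j=1}^p(Mu_{t_{j-1},t_j}-\varepsilon)_+.
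\end{equation}
Define
\[
X_k=\sup_{a\in\D}\big(\calE_{a,r}(x_a)+\calE_{a,1}(v_a)\big),\qquad Y_k=\sum_{a\in\D}\sum_{j=1}^p(Mu_{t_{j-1},t_j}-\varepsilon)_+.
\]
Since $x_a=x_a\wedge h_k$, we can use \eqref{eq:err} and Proposition \ref{prop:square}(ii) with the levels $h_k=2^r$ and $1$. This gives
\[
\|X_k\|^2\le C(16^{-r}2^r+1)\|f_k\|_1\le C\|f_k\|_1.
\]
Propositions \ref{prop:bounded} and \ref{prop:square}(i) give
\[
\|Y_k\|_1\le C\log\frac1\varepsilon\,\sum_{a\in\D}\big(\|z_a\|_1-\|z_{8a}\|_1\big)\le C2^k\|f_k\|_1.
\]
By \eqref{eq:sample} and \eqref{eq:voc},
\[
T^nf_k\wedge1\le2^{-k-2}+CA_{8a}T^af_k+X_k+Y_k,\qquad 4a\le n<8a.
\]

We now sum over $k$, with $n$ and $a$ fixed. Let $X=\sum_kX_k$ and $Y=\sum_kY_k$. Since $t\mapsto t\wedge1$ is subadditive on $[0,\infty)$, and by \eqref{eq:trivial},
\[
Mf\wedge1\le\tfrac14+CHf+X+Y.
\]
Here $\|Y\|_1\le Cm$, and $\|X\|\le C\sum_k\|f_k\|_1^{1/2}\le Cm^{1/2}$ by the Cauchy--Schwarz inequality. Thus \eqref{eq:hopf} and Chebyshev's inequality yield $\mu(Mf>1)\le Cm$. In view of \eqref{eq:m}, this proves \eqref{eq:max}.

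It remains to show convergence. If $f=(I-T)g$ with $g\in L^2$, then $\sum_n\|T^nf\|^2<\infty$ by \eqref{eq:ritt}, so $T^nf\to0$ almost everywhere. Hence we have convergence on $\ker(I-T)+\ran(I-T)$, which is dense in $L^2$ by the mean ergodic theorem. For $f\in L^2$, applying \eqref{eq:max} to $f\one_{\{|f|>\lambda\}}$ gives $\mu(Mf>2\lambda)\le C\lambda^{-2}\|f\|^2$. Therefore convergence extends to $L^2$. Finally, if $\Psi(|f|)$ is integrable, then $f\one_{\{|f|\le j\}}\in L^2$, while $M(f\one_{\{|f|>j\}})\to0$ in measure as $j\to\infty$ by \eqref{eq:max}. So $T^nf$ converges almost everywhere.
\end{proof}

\section{Optimality of $L\log\log L$ and a counterexample}\label{sec:lower}
The iterated logarithm could be suspected to be an artefact of the sampling. We now show that it is not, by a single example which serves for all parts of Theorem~\ref{thm:main}. The idea of storing mass on very small sets and releasing it with prescribed delays is Ornstein's \cite{Or68}, and Tao \cite{Ta15} transferred it to free groups. We replace their recursive constructions by an explicit schedule of delays, which keeps the height of the function under control.

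Let $d=2\rho\geq4$ and $q=d-1$. Constants in this section depend only on $d$. Consider the following Markov chain on the comb $\Z\times\N_0$.
\begin{itemize}
\item From any $(x,h)$ it moves to $(x,h+1)$ with probability $1/d$.
\item From $(x,h)$ with $h\ge1$ it moves to $(x,h-1)$ with probability $q/d$.
\item From $(x,0)$ it moves to each of $(x\pm1,0)$ with probability $1/d$, and it stays with probability $(d-3)/d$.
\end{itemize}
The chain is reversible for the weight $\pi(x,h)=q^{-h}$. Let $p_n$ denote its $n$-step transition probabilities and $P$ its transition operator, a self-adjoint contraction on $\ell^2(\pi)$. The next estimate follows a standard pattern, cf.\ \cite{BCK05}.

\begin{lemma}\label{lem:kernel}
There exists $c_0>0$ such that $p_n((x,0),(y,0))\ge c_0n^{-1/2}$ whenever $n\ge2$ and $|x-y|\le c_0\sqrt n$.
\end{lemma}
\begin{proof}
Let $n\geq1$ and $\varphi_n=P^n\one_{\{(x,0)\}}$. By reversibility, $\varphi_n\pi$ is the law at time $n$ of the chain started at $(x,0)$, and $\gamma:=\varphi_{2n}(x,0)=\|\varphi_n\|^2$. The first coordinate of the chain is a martingale with steps of size at most $1$. So $\varphi_n\pi$ gives mass at least $\frac34$ to the strip $\{(y,h):|y-x|<2\sqrt n\}$, whose weight is at most $8\sqrt n$. By the Cauchy--Schwarz inequality, $\gamma\ge1/(16\sqrt n)$.

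Since $(1-t^2)t^{2n}\le1/n$ on $[-1,1]$,
\[
\frac12\sum_{\alpha,\beta}\pi(\alpha)p_2(\alpha,\beta)|\varphi_{2n}(\alpha)-\varphi_{2n}(\beta)|^2=\langle(I-P^2)P^{2n}\varphi_n,\varphi_n\rangle\le\frac\gamma n.
\]
Moreover $p_2((y,0),(y+1,0))\ge d^{-2}$ for all $y$. It follows that
\[
|\varphi_{2n}(y,0)-\gamma|^2\le d^2|x-y|\,\frac{\gamma}{n}\le\frac{\gamma^2}4\qquad\text{if }|x-y|\le\frac{\sqrt n}{64d^2}.
\]
For such $y$ we get $p_{2n}((x,0),(y,0))\ge1/(32\sqrt n)$. Odd times are reached by staying once at $(y,0)$, which has probability at least $1/d$.
\end{proof}

\begin{proposition}\label{prop:example}
There exist $c_1,C_1>0$ with the following property. For every $J\in\N$ there are a measure preserving action of $\F$ on a probability space and a function $f_J\ge0$ such that, with $N_J=e^{C_1J}$,
\[
\|f_J\|_1\le1,\qquad\|f_J\|_\infty\le e^{N_J},\qquad\mu\Big(\max_{n\le N_J}\sigma_1^{2n}f_J\ge c_1J\Big)\ge\frac13.
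\]
\end{proposition}
\begin{proof}
We first work on the comb. Let $\Gamma$ be a large integer which depends only on $d$. For $0\le x<4^J$ with binary expansion $x=\sum_{i<2J}x_i2^i$, put
\[
\tau(x)=\sum_{i<2J}x_i4^i,\qquad h(x)=(d-2)\Gamma\tau(x),\qquad n(x)=d\,\Gamma\tau(x).
\]
Note that $n(x)$ is even and $h(x)\le n(x)\le d\,\Gamma16^J$. Let $\alpha_x=(x,h(x))$ and
\[
\phi=\sum_{0\le x<4^J}q^{h(x)}\one_{\{\alpha_x\}}.
\]
By reversibility,
\begin{equation}\label{eq:rev}
P^n\phi(y,0)=\sum_{0\le x<4^J}p_n(\alpha_x,(y,0)).
\end{equation}

Start the chain at $\alpha_x$ and let $\theta$ be the time of its first visit to $(x,0)$. This is a sum of $h(x)$ independent copies of the time needed to descend one level, which has mean $d/(d-2)$ and finite variance. So $\theta$ has mean $n(x)$, and its variance is at most $\Gamma16^J$ times a constant independent of $\Gamma$. For large $\Gamma$, Chebyshev's inequality shows that
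\begin{equation}\label{eq:punctual}
|\theta-n(x)|\le\tfrac13d\,\Gamma4^J
\end{equation}
with probability at least $\frac12$.

Fix $0\le y<4^J$ and an index $i$ with $J\le i<2J$ and $y_i=1$. Consider the $2^i$ numbers $x$ with $x_i=0$ and $x_j=y_j$ for all $j>i$. They satisfy $|x-y|<2^{i+1}$ and $|\tau(y)-\tau(x)-4^i|\le\frac134^i$. Hence \eqref{eq:punctual} implies
\[
\tfrac13d\,\Gamma4^i\le n(y)-\theta\le\tfrac53d\,\Gamma4^i.
\]
If $\Gamma$ is large, Lemma \ref{lem:kernel} applies to $x$, $y$ and every time in this range. By the strong Markov property, $p_{n(y)}(\alpha_x,(y,0))\ge2c_12^{-i}$ for some constant $c_1>0$. Different indices $i$ give disjoint sets of numbers $x$, so \eqref{eq:rev} yields
\begin{equation}\label{eq:digits}
P^{n(y)}\phi(y,0)\ge2c_1\sum_{i=J}^{2J-1}y_i.
\end{equation}
The right-hand side is at least $c_1J$ for at least half of all $y$.

Next, we reduce the first coordinate modulo $4^J$ and normalize $\pi$ to a probability measure on the quotient $\Sigma$, keeping the notation. This can only increase the transition probabilities, so \eqref{eq:digits} persists. The total weight of $\Sigma$ before normalization is $4^Jq/(q-1)$, which lies between $4^J$ and $\frac324^J$. Thus $\int\phi\,d\pi\le1$, and the points $(y,0)$ just found have measure at least $\frac13$. For large $C_1$ we also have $n(y)\le N_J$ and $\phi\le e^{N_J}$.

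It remains to realize $P$ as $\sigma_1$. View $\F$ as a $d$-regular tree, in which $g$ is adjacent to $gs$ whenever $s$ has length one. Choose a random colouring $\omega:\F\to\Sigma$ as follows. Colour a starting vertex $o$ according to $\pi$ and proceed outwards. At a vertex of colour $\alpha$, colour the remaining neighbours uniformly at random subject to the rule that, for each $\beta$, exactly $d\,p_1(\alpha,\beta)$ of all $d$ neighbours have colour $\beta$. This is possible because these numbers are integers and because $p_1(\beta,\alpha)>0$ implies $p_1(\alpha,\beta)>0$.

If $o'$ is adjacent to $o$, then $(\omega(o),\omega(o'))$ has the symmetric law $\pi(\alpha)p_1(\alpha,\beta)$. Given this pair, the two half-trees are coloured independently and by the same rule. Hence starting at $o'$ produces the same law $\mu$ as starting at $o$. So $\mu$ does not depend on the starting vertex, and it is invariant under the action $(g\omega)(g')=\omega(g^{-1}g')$. Let $f_J(\omega)=\phi(\omega(1))$, where $1$ is the identity of $\F$. The colouring rule gives $\sigma_1^nf_J(\omega)=(P^n\phi)(\omega(1))$ for all $n$, and $\omega(1)$ has law $\pi$. The assertion follows.
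\end{proof}

In particular, the order $\log N$ in Corollary \ref{cor:horizon} is best possible, already for $T=\sigma_1^2$ and $K=1$.

\begin{theorem}\label{thm:counter}
Let $\Phi$ be a Young function with $\liminf_{t\to\infty}\Phi(t)/(t\log\log t)=0$. Then there are a measure preserving action of $\F$ on a probability space and $f\ge0$ such that $\Phi(f)$ is integrable and
\[
\sup_n\sigma_1^{2n}f=\sup_n\sigma_{2n}f=\infty\qquad\text{almost everywhere.}
\]
\end{theorem}
\begin{proof}
Let $b_J=e^{N_J}$, so that $\log\log b_J=C_1J$. Since $\Phi(t)/t$ is nondecreasing, for $b_J\le t<b_{J+1}$ we have
\[
\frac{\Phi(b_J)}{Jb_J}\le2C_1\frac{\Phi(t)}{t\log\log t}.
\]
Hence, for $k\ge1$, we can choose $J_k\ge4^k$ with $\Phi(b_{J_k})/b_{J_k}\le4^{-k}J_k$. Let $\F$ act diagonally on the product of the spaces which Proposition \ref{prop:example} provides for $J_1,J_2,\dots$, and regard $g_k=4^kf_{J_k}/J_k$ as a function of the $k$-th coordinate. Then $g_k\le b_{J_k}$, and so
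\[
\int\Phi(g_k)\,d\mu\le4^{-k}J_k\|g_k\|_1\le1.
\]
By convexity, $f=\sum_{k\geq1}2^{-k}g_k$ satisfies $\int\Phi(f)\,d\mu\le1$. The events
\[
\Big\{\sup_n\sigma_1^{2n}g_k\ge c_14^k\Big\}
\]
are independent and have probability at least $\frac13$. Almost every point lies in infinitely many of them, and there $\sup_n\sigma_1^{2n}f=\infty$. Finally, $\sigma_1^{2n}$ is a convex combination of $\sigma_0,\sigma_2,\dots,\sigma_{2n}$, because the law of the simple random walk on $\F$ is radial.
\end{proof}

\section{Applications to conditional expectations and free groups}\label{sec:appl}
In this section $\mu$ is a probability measure, and $f\in L\log\log L$ means that $\Psi(|f|)$ is integrable. Theorem \ref{thm:max} and Proposition \ref{prop:product} have the following immediate consequence.

\begin{corollary}\label{cor:products}
Let $T$ be a finite product of self-adjoint Markov operators with spectrum in $[-\frac12,1]$. Then \eqref{eq:max} holds and $T^nf$ converges almost everywhere for every $f\in L\log\log L$. This applies to the square of any self-adjoint Markov operator and to any finite product of conditional expectations.
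\end{corollary}

Spherical averages are not the powers of one operator. We use the non-backtracking operator on an enlarged space, as Bufetov does in \cite{Bu02}.

\begin{corollary}\label{cor:free}
For every measure preserving action of $\F$ and every $f\in L\log\log L$, the averages $\sigma_{2n}f$ converge almost everywhere. Moreover, \eqref{eq:max} holds with $\sigma_{2n}$ in place of $T^n$ and a constant depending only on $\rho$.
\end{corollary}
\begin{proof}
Let $S$ be the set of the $d=2\rho$ elements of length one, with the uniform probability measure. On $\Omega\times S$ define
\[
VF(\omega,s)=F(s\omega,s^{-1}),\qquad WF(\omega,s)=\frac1{d-1}\sum_{s'\ne s}F(\omega,s').
\]
Both are self-adjoint Markov operators, $V^2=I$, and the spectrum of $W$ is contained in $\{1,-1/(d-1)\}$. Hence Corollary \ref{cor:products} applies to $T=(VW)^2=(VWV)W$. We have
\[
VWF(\omega,s)=\frac1{d-1}\sum_{s'\ne s^{-1}}F(s\omega,s').
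\]
For $F(\omega,s)=f(\omega)$, iteration shows that $(VW)^nF(\omega,s_1)$ is the mean of $f(s_n\cdots s_1\omega)$ over all reduced words of length $n$ which end in $s_1$. Thus $\sigma_{2n}f(\omega)=\frac1d\sum_{s\in S}T^nF(\omega,s)$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (i) holds, then $L_\Phi\subset L\log\log L$, and (ii)--(iv) follow from Corollaries \ref{cor:products} and \ref{cor:free}.

If (i) fails, take the action and the function $f$ from Theorem \ref{thm:counter}. They violate (iv), and also (ii), since $\sigma_1$ is a self-adjoint Markov operator. On $\Omega\times S$, let $\E_1$ be the conditional expectation with respect to the first coordinate. Since $V$ is induced by a measure preserving involution, $\E_2=V\E_1V$ is a conditional expectation as well. On functions of $\omega$ alone, $\E_1V$ acts as $\sigma_1$. Hence $(\E_1\E_2)^nf=\sigma_1^{2n}f$, and (iii) fails.
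\end{proof}

\begin{rem}
Let $(T(t))_{t\ge0}$ be a semigroup of sub-Markov operators which is bounded analytic on $L^2$. Then the operators $T(2^{-j})$ satisfy \eqref{eq:ritt} with a common constant. By monotone convergence, \eqref{eq:max} holds for the supremum of $|T(t)f|$ over all dyadic rationals $t\geq0$. For symmetric semigroups the constant is absolute.
\end{rem}

\section{Discussion and Outlook}\label{sec:outlook}
Theorem \ref{thm:main} settles the problem within the scale of Orlicz spaces, but smaller classes of operators may behave better. For instance, let $\nu$ be a probability measure on $\Z$ with $|1-\hat\nu|\le C(1-|\hat\nu|)$, and let $Tf=\sum_j\nu(j)f\circ\vartheta^j$ for an invertible measure preserving map $\vartheta$. Convergence of $T^nf$ for $f\in L^p$, $p>1$, goes back to Bellow, Jones and Rosenblatt \cite{BJR94}. By the spectral theorem $T$ is analytic, so Theorem \ref{thm:max} gives convergence on $L\log\log L$ without any moment condition on $\nu$. The example of Section \ref{sec:lower} is not of this form and does not decide the following.

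\begin{question}
Is $L\log\log L$ still optimal for these convolution powers?
\end{question}

In another direction, positivity of $T$ was essential for Proposition \ref{prop:square}, where it makes the inputs nonnegative and hence summable in $L^1$.

\begin{question}
Does Theorem \ref{thm:max} hold for every operator which contracts $L^1$ and $L^\infty$ and satisfies \eqref{eq:ritt}, positive or not?
\end{question}

\appendix
\section{A technical lemma}
The following is an inequality of Bernstein--Nikolskii type with an exponentially small error. The binomial polynomial in its proof is familiar from maximally flat filters, see \cite[Ch.~6]{Da92}.

\begin{lemma}\label{lem:app}
Let $T$ be an analytic sub-Markov operator, $g\in\calP$ and $a,r\in\N$. Then there exists a function $\calE_{a,r}(g)\ge0$ such that \eqref{eq:err} holds and \eqref{eq:size}, \eqref{eq:slope} hold for $3a\le n<7a$.
\end{lemma}
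\begin{proof}
Let $k=\lfloor a/r\rfloor$ and $L=\lfloor k/(32K)\rfloor$. If $L=0$, then $a\le Cr$. Since $T^ng$ and $T^{n+1}g$ lie between $0$ and $8aA_{8a}g$, we may then take $\calE_{a,r}(g)=0$.

Now let $L\ge1$, so that $a/L\le128Kr$. Consider the Laurent polynomials
\[
F(\zeta)=\frac1{L^2}\sum_{i,j=0}^{L-1}\zeta^{i-j},\qquad Q=\sum_{i=r+1}^{2r}\binom{2r}{i}F^i(1-F)^{2r-i}=:\sum_j\kappa_j\zeta^j.
\]
We have $\kappa_j=0$ unless $|j|<2rL\le a/16$. On the unit circle,
\[
0\le F(e^{it})\le\min\big(1,\pi^2(Lt)^{-2}\big),\qquad|t|\le\pi.
\]
There $Q$ is the probability that a binomial variable $Z$ with parameters $2r$ and $F$ exceeds $r$. Markov's inequality for $Z(Z-1)$, whose mean is $2r(2r-1)F^2$, gives $0\le Q\le4F^2$. Integrating $Q$ and $|1-\zeta|Q$ over the circle, we find
\[
|\kappa_j|\le C/L,\qquad|\kappa_{j-1}-\kappa_j|\le C/L^2.
\]
For $3a\le n\le7a$ let $\tilde x_n=\sum_j\kappa_jT^{n+j}g$. Only powers $T^l$ with $0\le l<8a$ occur, and $T^lg\ge0$. Thus, for $3a\le n<7a$,
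\begin{equation}\label{eq:mainterm}
|\tilde x_n|\le CrA_{8a}g,\qquad a|\tilde x_{n+1}-\tilde x_n|\le Cr^2A_{8a}g.
\end{equation}

Let $R_0$ and $R_1$ be obtained by inserting $T$ in the polynomials $\zeta^kF(\zeta)$ and $\zeta^k(1-F(\zeta))$, respectively. Then $T^ng-\tilde x_n=T^{n-2a}y$, where
\[
y=T^{2a-2rk}\sum_{i=0}^r\binom{2r}{i}R_0^iR_1^{2r-i}g.
\]
The operator $R_0$ is a convex combination of powers of $T$, so $\|R_0\|\le1$. The operator $R_1$ is a convex combination of the differences $T^k-T^{k+j}$ with $|j|<L$. Therefore $\|R_1g\|\le\osc_a(g)$ and, by \eqref{eq:ritt}, $\|R_1\|\le2KL/k\le\frac1{16}$. Consequently,
\[
\|y\|\le4^r16^{1-r}\osc_a(g)=16\cdot4^{-r}\osc_a(g).
\]
Define
\[
\calE_{a,r}(g)=\max_{a\le l<5a}\big(|T^ly|+a|T^l(I-T)y|\big).
\]
Then \eqref{eq:size} and \eqref{eq:slope} follow from \eqref{eq:mainterm}. For any $y'\in L^2$,
\[
\max_{a\le l<5a}|T^ly'|\le|T^ay'|+\sum_{l=a}^{5a-1}|T^l(I-T)y'|.
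\]
We use this for $y'=y$ and $y'=a(I-T)y$. By \eqref{eq:ritt} and its consequence $\|T^l(I-T)^2\|\le4K^2/l^2$, we get $\|\calE_{a,r}(g)\|\le C\|y\|$, which proves \eqref{eq:err}.
\end{proof}

\end{document}
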